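\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{main}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\vac}{\mathbf{1}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sgn}{sgn}

\title{On irreducible weak modules for reductive orbifolds:\\
irregular twisted modules and a Levelt--Turrittin theorem}
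\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $V$ be a simple vertex algebra of countable dimension and let $G$ be a
reductive group of automorphisms of $V$. We prove that every irreducible weak
$V^G$--module is a subquotient of a $V$--module twisted by a formal
$G$--connection. The connection may have an irregular singularity, and it is
defined over an extension of $\C$ of finite transcendence degree. We assume no
grading, finite generation or cofiniteness, either for $V$ or for the module.
We also determine which irreducible weak $V^G$--modules embed in an irreducible
twisted module over $\C$. For finite $G$ all of them do. An example with
$G=\C^\times$ shows that irregular singularities, subquotients and field
extensions are all needed in general.
\end{abstract}

\section{Introduction}

\subsection*{Orbifolds and twisted modules}
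Let a group $G$ act on a simple vertex algebra $V$. Orbifold theory rests on two
expectations \cite{DVVV,DM}. The first is that twisted $V$--modules decompose
over $V^G$ according to a Schur--Weyl duality. The second is that every
irreducible $V^G$--module comes from a twisted $V$--module.

For finite $G$, the second statement was proved by Dong, Ren and Xu \cite{DRX}
under regularity and positivity assumptions, and by McRae \cite{Mc} for modules
in a vertex tensor category. Riesen \cite{Ri} recently showed that
$C_2$--cofiniteness passes to finite orbifolds, so McRae's theorem now applies to
every simple $C_2$--cofinite $V$ of CFT type. For continuous groups, $V^G$ is
typically far from $C_2$--cofinite. The Heisenberg algebra, the Virasoro algebra
at $c=1$ and the algebras $\mathcal W_{1+\infty,-n}$ are such orbifolds, and they
have large families of irreducible modules with no grading at all.

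\subsection*{Results on weak modules}
Adamovi\'c, Lam, Pedi\'c Tomi\'c and Yu \cite{ALPY1,ALPY2} began to extend
orbifold theory to weak modules, and in particular to modules of Whittaker type.
For finite $G$ they proved an irreducibility criterion for restrictions to $V^G$.
The full Schur--Weyl duality followed in \cite{DRY,Ta2}. In the opposite
direction, Tanabe \cite{Ta1} showed that irreducible $M(1)^+$--modules with a
Whittaker vector come from untwisted or twisted $M(1)$--modules.

The case of infinite groups is raised in \cite{ALPY2} and left open there,
because irreducibility fails in examples \cite{AP}. Feigin and Lentner \cite{FL}
proposed that, for a Lie group, modules should be twisted by connections on the
formal punctured disc. For symplectic fermions they found that irregular
connections produce Whittaker modules for the Virasoro algebra. Iwane \cite{Iw}
gave a general definition for graded vertex algebras, and identified the regular
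singular case with the logarithmic twisted modules of \cite{Hu,Ba}. These works
produce $V^G$--modules from connections. We show that every irreducible weak
$V^G$--module is obtained in this way.

\subsection*{Main results of the paper}
Let $V$ be a simple vertex algebra of countable dimension. Let $G$ be a reductive
algebraic group, not necessarily connected, acting faithfully and rationally on
$V$ by automorphisms. In a twisted module (Definition \ref{def:tw}) the fields may
involve $y^\lambda$, $\log y$ and $\exp(q)$, where $q$ is a polynomial in negative
rational powers of $y$. The differential Galois group of these functions is
required to act on the fields through $G$.

\begin{main}[cf. Theorem \ref{main1}]
Every irreducible weak $V^G$--module is a subquotient of a twisted $V$--module
defined over an algebraically closed field $\kk\supset\C$ of finite transcendence
degree.
\end{main}

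Every twisted module restricts to a weak $V^G$--module. So the irreducible weak
$V^G$--modules are exactly the irreducible subquotients of twisted modules. The
next theorem describes when no field extension is needed. It uses finitely many
two-point fields $F_i(y,z)$ with coefficients in $V^G$, defined in
Section \ref{sec:prod}.

\begin{main}[cf. Theorem \ref{main2}]
For an irreducible weak $V^G$--module $W$ the following are equivalent.
\begin{itemize}
\item[(1)] $W$ is a subquotient of a twisted $V$--module over $\C$.
\item[(2)] $W$ is a submodule of an irreducible twisted $V$--module over $\C$.
\item[(3)] For some $0\ne w\in W$, each $F_i(y,z)w$ is a finite sum of Laurent
series in $y,z$ multiplied by powers, logarithms and exponentials.
\end{itemize}
\end{main}

\subsection*{Finite vs. reductive groups}
\begin{itemize}
\item For finite $G$ our twisted modules are the usual ones. The two theorems then
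say that every irreducible weak $V^G$--module lies in an irreducible weak
$g$--twisted module (Corollary \ref{finite}).

\item For $G=\C^\times$ there is an irreducible weak $V^G$--module which is a
submodule of no twisted module, and a subquotient of no twisted module over $\C$
(Proposition \ref{sharp}). We do not claim that the twisted module in Main
Theorem 1 is unique, or that it can be chosen irreducible.

\item Two devices in the proof appear, for finite groups, in \cite{Ri}. One is
translating an invariant subset of the fields in a product. The other is inserting
auxiliary pairs of fields which contract to the vacuum. There they bound the
number of derivatives in a $C_2$--type quotient. We combine them with the
determinant relations of classical invariant theory, which Linshaw used for
reductive orbifolds \cite{Lin}. The outcome is a Cayley--Hamilton identity for
differentiation (Lemma \ref{CH}). It allows us to imitate the Levelt--Turrittin
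reduction of a formal connection \cite[Chapter 3]{PS}, although no connection and
no finite-dimensional space of solutions is given in advance.
\end{itemize}

\subsection*{Organization of the paper}
Section \ref{sec:basics} defines twisted modules and proves three general lemmas.
Section \ref{sec:prod} treats products of invariant fields. Section \ref{sec:LT}
contains the Levelt--Turrittin theorem for weak modules, which is the core of the
argument. The twisted modules are constructed in Section \ref{sec:main}.
Section \ref{sec:app} gives applications and examples.

\section{Basics}\label{sec:basics}

We refer to \cite{LL} for vertex algebras and weak modules. Throughout, $V$ is a
vertex algebra over $\C$ of countable dimension which is \emph{simple}, that is,
irreducible as a module over itself. The reductive group $G$ acts faithfully by
automorphisms, and $V$ is a sum of finite-dimensional algebraic representations
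of $G$. We put $U=V^G$ and let $\pi:V\to U$ be the invariant projection.

The letter $\kk$ denotes an algebraically closed field containing $\C$. A module
\emph{over $\kk$} is a $\kk$--vector space on which the fields act $\kk$--linearly.
Its submodules are $\kk$--subspaces, with one exception. We say that an irreducible
weak $U$--module $W$ \emph{occurs in} $M$ if $W$ is a subquotient of $M$ regarded
as a $U$--module over $\C$.

Let $\cQ=\bigoplus_{r\in\Q_{>0}}\kk y^{-r}$, where $y^{-r}$ is said to have degree
$r$. Let $\cP$ be the differential $\kk$--algebra with the basis of
\emph{monomials}
\[
\exp(q)\,y^\lambda(\log y)^i\qquad(q\in\cQ,\ \lambda\in\kk,\ i\ge0).
\]
Let $\Gamma$ be the group of differential automorphisms of $\cP$ given by
\begin{equation}\label{gamma}
y^\lambda\mapsto\omega(\lambda)y^\lambda,\qquad \log y\mapsto\log y+c,\qquad
\exp(q)\mapsto\chi(q)\exp(q^\omega).
\end{equation}
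Here $\omega:\kk/\Z\to\kk^\times$ and $\chi:\cQ\to\kk^\times$ are group
homomorphisms, $c\in\kk$, and $q^\omega$ is the result of the first substitution.
For a $\kk$--vector space $T$ put
\[
T\{y_1,\dots,y_n\}=T[[y_1,\dots,y_n]]\otimes_{\kk[y_1,\dots,y_n]}\cP^{\otimes n}.
\]
The group $\Gamma$ acts in each variable, and $T\{y\}^\Gamma=T((y))$. The kernel
of $\partial/\partial y_n$ is $T\{y_1,\dots,y_{n-1}\}$.

\begin{defn}\label{def:tw}
A \emph{$\cP$--module} over $\kk$ is a $\kk$--vector space $M$ with a linear map
$Y:V\otimes\kk\to\Hom_\kk(M,M\{y\})$ satisfying the following conditions.
\begin{itemize}
\item[(1)] $Y(\vac,y)=\mathrm{Id}$, and $Y(b,y)M\subset M((y))$ for $b\in U$.
\item[(2)] For $u,v\in V$ there is $L\ge0$ such that, for each $f\in M$, the series
\[
(y-z)^LY(u,y)Y(v,z)f\quad\text{and}\quad(y-z)^LY(v,z)Y(u,y)f
\]
are one and the same element of $M\{y,z\}$, whose Taylor expansion at $y=z+x$ is
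$x^LY(Y(u,x)v,z)f$.
\end{itemize}
It is a \emph{twisted $V$--module} if there is a homomorphism
$\sigma:\Gamma\to G(\kk)$ such that
\[
\gamma\,Y(v,y)=Y(\sigma(\gamma)v,y)\qquad(\gamma\in\Gamma,\ v\in V).
\]
\end{defn}

Condition (2) is locality and associativity, in the form used in \cite{Li,Ba}. In
particular every $\cP$--module is a weak $U$--module.

\begin{rem}
The group $\Gamma$ is the universal differential Galois group of $\kk((y))$
\cite[Chapters 3 and 10]{PS}. Thus $\sigma$ records the exponential factors and
the formal monodromy of a $G$--connection on the formal punctured disc, and
$Y(v,y)$ is the field written in a horizontal frame. This interpretation is not
used in the proofs.
\end{rem}

For $v_a\in V$ we write $v_1(p_1)\cdots v_n(p_n)$ for the element of
$V[[p_1,\dots,p_n]][(p_a-p_b)^{-1}]$ which expands to
$Y(v_1,p_1)\cdots Y(v_n,p_n)\vac$. It does not depend on the order of the factors.
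Its \emph{numerator} is the power series obtained on multiplying by
$\prod_{a<b}(p_a-p_b)^L$. Here and below, each exponent $L$ is an even order of
locality for the vectors placed at the two points.

\begin{lemma}\label{dual}
Let $E\subset V$ be a finite-dimensional $G$--submodule. There are finitely many
$G$--maps $v_i:E^*\to V$ and integers $n_i$ such that
$\sum_i v_i(\alpha)_{n_i}e=\alpha(e)\vac$ for all $\alpha\in E^*$, $e\in E$.
\end{lemma}

\begin{proof}
Let $e_1,\dots,e_d$ be a basis of $E$. Since $V$ has countable dimension,
$\End_V(V)=\C$. By the density theorem, $(e_1,\dots,e_d)$ generates the
$V$--module $V^d$. The submodule generated by a vector is spanned by its images
under single modes \cite[Proposition 4.5.6]{LL}. This gives the identity with
linear maps $v_i$. Now replace each $v_i$ by its projection to $\Hom(E^*,V)^G$.
\end{proof}

Inside any product of fields we therefore have
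\begin{equation}\label{contract}
\sum_i\Res_{z=t}\,(z-t)^{n_i}\,v_i(\alpha)(z)\,e(t)=\alpha(e).
\end{equation}
We call this operation \emph{contracting $z$ with $t$}.

The lemma shows that the set of irreducible representations in $V$ is closed under
duals. So we can fix, for the rest of the paper, a faithful self-dual
$G$--submodule $E\subset V$ of finite dimension $d$. We also fix dual bases
$e_\beta$, $e^*_\beta$, the data $v_i,n_i$, and one exponent $L$ for all vectors
of $E+\sum_iv_i(E^*)$.

\begin{lemma}\label{gen}
The vertex algebra $V$ is generated by $U$ and $E$.
\end{lemma}

\begin{proof}
Every irreducible representation of $G$ is a summand of some $E^{\otimes n}$. So
$V$ is spanned by the images of $G$--maps $u:E^{\otimes n}\to V$. The numerator of
\[
\sum_{\beta_1,\dots,\beta_n}u(e_{\beta_1}\otimes\dots\otimes e_{\beta_n})(y)
\prod_jv_{i_j}(e^*_{\beta_j})(z_j)
\]
has coefficients in $U$. Insert $e'_1(t_1)\cdots e'_n(t_n)$ with $e'_j\in E$ and
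contract each $z_j$ with $t_j$. The result is
$u(e'_1\otimes\dots\otimes e'_n)(y)$, and its coefficients lie in the subalgebra
generated by $U$ and $E$.
\end{proof}

Fix an irreducible weak $U$--module $W$. Call a nonzero module \emph{saturated} if
$W$ occurs in each of its nonzero submodules.

\begin{lemma}\label{spec}
Let $M$ be a weak $U$--module or a $\cP$--module over $\kk$ in which $W$ occurs.
Let $R$ be a finitely generated commutative $\kk$--algebra acting on $M$ by
endomorphisms. Then there are an algebraically closed field $\kk'\supset\kk$ of
finite transcendence degree, a $\kk$--algebra map $R\to\kk'$, and an $R$--stable
subquotient $M_1$ of $M$, such that $M_1\otimes_R\kk'$ has a saturated quotient.
\end{lemma}

\begin{proof}
Modules in which $W$ does not occur are closed under sums and extensions. After
dividing by the largest $R$--stable submodule of this kind, we may assume that $W$
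occurs in every nonzero $R$--stable submodule of $M$. Let $\mathfrak p$ be maximal
among the annihilators in $R$ of nonzero vectors. Then $\mathfrak p$ is prime, and
$M_1=\{f\in M:\mathfrak pf=0\}$ is a nonzero submodule which is torsion-free over
$R/\mathfrak p$. Let $\kk'$ be an algebraic closure of the fraction field of
$R/\mathfrak p$. Then $M_1$ embeds in $M_1\otimes_R\kk'$, so $W$ occurs there.
Divide by the largest submodule in which $W$ does not occur.
\end{proof}

\section{On products of invariant fields}\label{sec:prod}

A \emph{cluster} is a set of formal points $p_0=t$, $p_1=t+x_1,\dots,p_r=t+x_r$,
with \emph{base point} $t$. A $T$--valued \emph{series} on it is an arbitrary
formal sum of terms $\mu(t)x^\kappa$ with coefficients in $T$, where $\mu$ is a
monomial of $\cP$. Functions of the $p_b$ are always expanded in nonnegative
powers of the $x_b$.

\begin{defn}
A \emph{shape} is a family $(f_\iota)$ of $\kk$--valued series with the following
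properties. Each $\mu(t)x^\kappa$ appears in only finitely many $f_\iota$. A
possibly infinite sum $\sum c_\iota f_\iota$ vanishes only if all $c_\iota=0$. For
each $T$, the set of such sums with $c_\iota\in T$ is stable under multiplication
by the $p_b$. These sums are said to \emph{have the shape} $(f_\iota)$.
\end{defn}

Applying linear functionals shows that the vectors $c_\iota\in T$ are unique, and
that
\begin{equation}\label{subspace}
\text{the $c_\iota$ lie in every subspace containing the coefficients of the
series.}
\end{equation}

Let $s\ge0$ be real. A series in $T((t^{1/m}))[[x]]$ is \emph{$s$--bounded} if, for
some $c$, the coefficient of each $(x/t)^\kappa$ has order at least $-s|\kappa|-c$
in $t$. For rational $s$ we take $ms\in\Z$ and use the \emph{$s$--coordinates}
\[
X_b=\varphi(p_b)-\varphi(t),\qquad
\varphi(p)=p^{-s}\ \ (s>0),\qquad\varphi(p)=\log p\ \ (s=0).
\]
Thus $p_b=t(1+t^sX_b)^{-1/s}$ or $p_b=t\exp X_b$. In both cases $t^sX_b$ and
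$x_b/t$ are power series in each other. Hence, for $\varepsilon\ge0$, a series is
$(s+\varepsilon)$--bounded if and only if all its terms $t^aX^\kappa$ satisfy
$a\ge-\varepsilon|\kappa|-c$ for some $c$. For $\bq=(q_1,\dots,q_r)\in\cQ^r$ put
\[
\exp(\bq)=\exp\sum_b\bigl(q_b(p_b)-q_b(t)\bigr).
\]

\begin{lemma}\label{unique}
\emph{(1)} Fix $s\in\Q_{\ge0}$, $m$, $c$, and finitely many tuples $\bq$ whose
entries have only terms of degree $>s$. Then the series $\exp(\bq)t^aX^\kappa$,
with $a\in\frac1m\Z$ and $a\ge-c$, form a shape.

\emph{(2)} Expansion is injective on $T\{p_0,\dots,p_r\}$. So if $\cP'\subset\cP$
is spanned by finitely many monomials, the monomials of
$\kk[p_0,\dots,p_r]\,\cP'^{\otimes(r+1)}$ form a shape.
\end{lemma}

\begin{proof}
Only independence needs proof, and we may take $T=\kk$.

(1) Enlarge $m$ so that all exponents lie in $\frac1m\Z$. Take a shortest relation
$\sum\exp(\bq)f_{\bq}=0$ with nonzero $f_{\bq}\in\kk[[X]]((t^{1/m}))$. It contains
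two tuples with $q_b\ne q'_b$ for some $b$. Apply $\partial=\partial/\partial X_b$.
Minimality gives
\[
\partial\bigl(q_b(p_b)-q'_b(p_b)\bigr)\,f_{\bq}f_{\bq'}
=f_{\bq}\,\partial f_{\bq'}-f_{\bq'}\,\partial f_{\bq}.
\]
The first factor has order $s-\deg(q_b-q'_b)<0$ in $t$, whereas $\partial$ does not
lower orders. This is a contradiction.

(2) Write an element of the kernel as a finite sum of terms
$\exp(\sum q_b(p_b))\,p^\lambda(\log p)^if(p)$ with $f\in\kk[[p]]$. Such a term
expands to $\exp(\bq)\exp(\sum q_b(t))\,t^{\sum\lambda_b}$ times a polynomial in
$\log t$ with $0$--bounded coefficients. By (1) with $s=0$, we may assume that all
terms have the same $q_0,\dots,q_r$, and cancel the exponential. What remains is a
sum of monomials $p^\lambda(\log p)^i$, with finitely many for each value of
$\sum\lambda_b$. Their expansions
$t^{\sum\lambda_b}\prod_b\exp(\lambda_bX_b)(\log t+X_b)^{i_b}$, where $X_0=0$, are
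linearly independent.
\end{proof}

A series is \emph{elementary} if it is the expansion of an element of
$T\{p_0,\dots,p_r\}$. Expansion in only some of the variables is also injective,
since the full expansion factors through it.

Now let $H$ be a weak $U$--module over $\kk$ and $w\in H$. Let
$\sum u_0\otimes\dots\otimes u_r\in V^{\otimes(r+1)}$ be $G$--invariant. The
numerator of $\sum u_0(0)u_1(x_1)\cdots u_r(x_r)$ is an element $\mathbf B(x)$ of
$U[[x]]$. We call $B=Y_H(\mathbf B(x),t)$ the \emph{field} of the tensor.

\begin{lemma}\label{local}
Let $B_1,\dots,B_n$ be such fields, on disjoint clusters with base points $t_a$.
Let $P=\prod(p-p')^L$, the product over pairs of points in different clusters.
\begin{itemize}
\item[(1)] $PB_1\cdots B_nw$ is independent of the order of the factors. Its
expansion on the union of the clusters is $Bw$, where $B$ is the field of the
tensor product.
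\item[(2)] If $B_aw$ has the shape $(f^a_\iota)$ for each $a$, then
$PB_1\cdots B_nw=\sum c_{\iota_1\dots\iota_n}f^1_{\iota_1}\cdots f^n_{\iota_n}$
with unique $c_{\iota_1\dots\iota_n}\in H$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) In $V$, the series $P\,Y(\mathbf B_1,t_1)\cdots Y(\mathbf B_n,t_n)\vac$ is the
numerator of the tensor product. In particular, the factors of $P$ joining two
clusters remove the singular part of the operator product of $\mathbf B_a$ and
$\mathbf B_b$. Both assertions now follow from the commutator formula and weak
associativity for $H$, applied to each coefficient in the variables $x$.

(2) Placing $B_a$ on the right shows that the product has the shape $(f^a_\iota)$,
as a series whose values are series on the other clusters. Decompose it on one
cluster at a time. By \eqref{subspace}, the components keep their shapes on the
remaining clusters.
\end{proof}

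Let $F_i(y,z)$ be the field of $\sum_\beta e_\beta\otimes v_i(e^*_\beta)$ with base
point $z$. That is,
\[
F_i(z+x,z)=Y_H\Bigl(x^L\sum_\beta Y(e_\beta,x)v_i(e^*_\beta),\,z\Bigr).
\]
Consider a cluster $y_0,\dots,y_d,z_0,\dots,z_d$ with base point $t=y_1$, and attach
a label $i_j$ to each $z_j$. For a permutation $\tau$ of $\{0,\dots,d\}$, place
$e_{\beta_j}$ at $y_j$ and $v_{i_{\tau j}}(e^*_{\beta_j})$ at $z_{\tau j}$, and sum
over the $\beta_j$. Let $\Psi_\tau$ be the field of this tensor, applied to $w$.
Since $\bigwedge^{d+1}E=0$,
\begin{equation}\label{det}
\sum_{j=0}^d\Psi^{(j)}=0,\qquad\text{where}\quad
\Psi^{(j)}=\sum_{\tau0=j}\sgn(\tau)\Psi_\tau .
\end{equation}
By Lemma \ref{local}, $\Psi^{(j)}$ is the expansion of a product on two clusters,
\[
\Phi_j=P_j\,F_{i_j}(y_0,z_j)\,D_j\,w .
\]
Here $D_j$ is a field on the other $2d$ points, with base point $t$. The next lemma
recovers $F_{i_0}w$ from $\Phi_0$.

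\begin{lemma}\label{unit}
Let $x$ denote the variables of the cluster of $D_0$. The identity of $H$ is a
finite linear combination of Taylor coefficients $[x^\kappa]D_0$, for various labels
$i_1,\dots,i_d$. Consequently, for some $N$,
\begin{equation}\label{recover}
(y_0-t)^N(z_0-t)^NF_{i_0}(y_0,z_0)w
\end{equation}
is a finite sum of coefficients $[x^\kappa]\Phi_0$ multiplied by polynomials in
$y_0,z_0,t$.
\end{lemma}

\begin{proof}
In the tensor defining $D_0$, contract $z_j$ with $y_j$ for $1\le j\le d$. By
\eqref{contract} the result is
$\sum_{\tau\in S_d}\sgn(\tau)\,d^{\,\#\text{cycles}(\tau)}\vac=d!\,\vac$. So $\vac$
lies in the span of the coefficients of the numerators, which is the first claim.
For large $N$, the Taylor coefficients of $(y_0-t)^N(z_0-t)^NP_0^{-1}$ up to a given
order in $x$ are polynomials. This gives the second claim.
\end{proof}

\section{A Levelt--Turrittin theorem for weak modules}\label{sec:LT}

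\begin{thm}\label{LT}
Let $W$ be an irreducible weak $U$--module. There are a field $\kk$ of finite
transcendence degree over $\C$, a saturated weak $U$--module $H$ over $\kk$, and
$0\ne w\in H$, such that all $F_i(y,z)w$ are elementary.
\end{thm}

The proof lowers the growth rate of $F_iw$ in finitely many steps. We first show
that this rate is finite. In the lemmas below, $H$ is a weak $U$--module over $\kk$
and $w\in H$.

\begin{lemma}\label{slope}
The series $F_iw$ are $s$--bounded for some integer $s$.
\end{lemma}

\begin{proof}
Use the coordinate $X=\log(y/z)$. Let $g(k)\ge0$ be the largest pole order in $z$ of
the coefficients of $X^{k'}$, $k'\le k$, in the $F_iw$. We must show that $g$ grows
at most linearly. The monomials $z^aX^k$ with $a\ge-g(k)$ form a shape. By
Lemma \ref{local}, $\Psi_\tau$ is the expansion of a sum of terms
$\prod_jz_{\tau j}^{a_j}\log(y_j/z_{\tau j})^{k_j}$ with $a_j\ge-g(k_j)$. Put
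$\theta_j=y_j\partial_{y_j}$ and $\eta_j=z_j\partial_{z_j}$. Then
$\theta_j+\eta_{\tau j}$ multiplies such a term by $a_j$. So, on the diagonal where
all points equal $t$,
\begin{equation}\label{pole}
\prod_j\theta_j^{k_j}(\theta_j+\eta_{\tau j})^{l_j}\,\Psi_\tau\quad
\text{has a pole of order at most }\sum_jg(k_j).
\end{equation}

Apply $\partial_t^{2N}$ to the identity \eqref{recover}, then apply $\theta_0^k$, and
restrict to the diagonal. This expresses the coefficient of $X^k$ in $F_{i_0}w$
through the restrictions of series $t^a\theta_0^{k'}\rho\Psi^{(0)}$. Here $k'\le k$,
$\rho$ is a monomial in the $\theta_j,\eta_j$ with $j\ge1$, and $|a|,\deg\rho\le c$
for a constant $c$ independent of $k$.

To estimate $\theta_0^k\rho\Psi^{(0)}$, put $\cL=\prod_{j=1}^d(\theta_0+\eta_j)$.
Repeated division by $\cL$ gives
\[
\theta_0^k=\sum_l\theta_0^{\lceil k/2\rceil}\cL^l\,r_l ,
\]
where $r_l\in\C[\theta_0,\eta_1,\dots,\eta_d]$ is homogeneous of degree
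$\lfloor k/2\rfloor-dl$ and has degree less than $d$ in $\theta_0$.

If $l\le k/4d$, apply \eqref{pole} with $\tau0=0$. The exponents which arise satisfy
$k_0\le3k/4+d+1$, $k_1+\dots+k_d\le k/2+c$ and $\sum k_j\le k+c$. If $l>k/4d$, use
\eqref{det} to replace $\Psi^{(0)}$ by the $\Psi_\tau$ with $\tau0\ne0$. Then $\cL^l$
contains the factor $(\theta_0+\eta_{\tau0})^l$, so $\sum k_j\le k+c-l$. With
$\nu=1-1/(5d)$, we obtain a constant $c'$ such that, for all $k$,
\[
g(k)\le c'+\max\Bigl\{\sum_{j=0}^dg(k_j):\ \sum_jk_j\le k+c,\ \ k_j\le\nu k\Bigr\}.
\]
Let $b(k)$ be the maximum of $1$ and the numbers $g(k')/(k'+1)$ for $k'\le k$. Then
$g(k)/(k+1)\le b(\nu k)\bigl(1+c''/(k+1)\bigr)$ for a constant $c''$. Hence
$b(\nu^{-n-1})\le b(\nu^{-n})(1+c''\nu^n)$ for all $n\ge0$, and $b$ is bounded.
\end{proof}

\begin{defn}
Let $s\in\Q_{\ge0}$, and let $Q\subset\cQ$ be a finite set whose elements have only
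terms of degree $>s$. We say that $w$ has \emph{type} $(Q,s)$ if, for all $i$,
\[
F_i(y,z)w=\sum_{q\in Q}\exp\bigl(q(y)-q(z)\bigr)F_{i,q}
\]
with $s$--bounded series $F_{i,q}$. These series are unique by Lemma \ref{unique}.
\end{defn}

The next two lemmas have the following setting. The vector $w$ has type $(Q,s_1)$,
and the $F_{i,q}$ are $(s+\varepsilon)$--bounded, where $s$ is rational and
$0\le s\le s+\varepsilon\le s_1$. The number $s$ and all exponents in $Q$ and in the
$F_{i,q}$ lie in $\frac1m\Z$. We use $s$--coordinates.

The series $D_jw$ is a signed sum of expansions of products of $d$ fields $F_i$.
Applying Lemma \ref{local} first to these products and then to $\Phi_j$, we get
\[
\Phi_j=\sum_{\bq}\exp(\bq)\,\Phi_j^{\bq},\qquad
\Phi_j^{\bq}=\sum_{a,a'\in\frac1m\Z}z_j^a\,t^{a'}f^{\,j}_{a,a'} .
\]
Each $f^{\,j}_{a,a'}$ is a power series in $\varphi(y_0)-\varphi(z_j)$ and the
$s$--coordinates of the cluster of $D_j$. There is $c\ge0$ such that it has terms of
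degree $K$ only if $a,a'\ge-\varepsilon K-c$. The tuple $\bq$ assigns an element of
$Q$ to each $y_b\ne t$ and an element of $-Q$ to each $z_b$. In $\Phi_j$, its values
at $y_0$ and $z_j$ are opposite.

Fix a tuple $\bq$ with opposite values at $y_0$ and $z_0$, and let
$J=\{j\ge1:\bq(z_j)=\bq(z_0)\}$. By \eqref{det} and Lemma \ref{unique} for $s_1$,
\begin{equation}\label{detq}
\Phi_0^{\bq}+\sum_{j\in J}\Phi_j^{\bq}=0
\end{equation}
after expansion on the whole cluster. Write $f_{a,a'}=f^{\,0}_{a,a'}$. Among its
variables are $X_0=\varphi(y_0)-\varphi(z_0)$ and $X_j=\varphi(z_j)-\varphi(t)$ for
$1\le j\le d$. Put $\partial_j=\partial/\partial X_j$. The following lemma says that
$\partial_0$ satisfies a Cayley--Hamilton identity with roots $-\partial_j$.

\begin{lemma}\label{CH}
Let $K\ge0$ be an integer and $A=\varepsilon K+c$. Suppose that $b=a+a'\ge-2A$, and
put $l=\lfloor2m(b+2A)\rfloor+1$. Define a polynomial of degree at most $l$ by
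\[
p(\xi)=\xi^l\quad(s>0),\qquad
p(\xi)=\prod_{r\in\frac1m\Z\cap[-A,\,b+A]}(\xi-r)\quad(s=0).
\]
Then $\prod_{j\in J}p(\partial_0+\partial_j)\,f_{a,a'}$ has no terms of degree
$\le K-(d+1)l$.
\end{lemma}

\begin{proof}
Discard the terms of degree $>K$ in all $f^{\,j}_{a,a'}$. Now all exponents are at
least $-A$, and \eqref{detq} still holds in degrees $\le K$. Put
\[
\nabla_j=\frac{\partial}{\partial\varphi(y_0)}+\frac{\partial}{\partial\varphi(z_j)},
\qquad \cL=\prod_{j\in J}p(\nabla_j).
\]
The $\nabla_j$ commute with each other and with $t$. On $\Phi_0^{\bq}$ the operator
$\nabla_j$ acts as $\partial_0+\partial_j$. On $\Phi_j^{\bq}$ it acts only on the
power of $z_j$: it sends $z_j^r$ to $-(r/s)z_j^{r+s}$ if $s>0$, and to $rz_j^r$ if
$s=0$. So \eqref{detq} gives the following information on the expansion of
$\cL\Phi_0^{\bq}$ in degrees $\le K-dl$. If $s>0$, it has order at least $sl-2A$ in
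$t$. If $s=0$, its coefficient of $t^b$ vanishes.

Fix a monomial $\mu$ of degree $\le K-(d+1)l$, and let $c_r\in H$ be its coefficient
in $\cL f_{r,b-r}$. Only $r\in\frac1m\Z\cap[-A,b+A]$ can contribute. The number $n$ of
such $r$ satisfies $n-1\le m(b+2A)$, so $n\le l$. To expand on the whole cluster we
use one more variable, $Z=\varphi(z_0)-\varphi(t)$.

If $s>0$, then $z_0^r=t^r(1+t^sZ)^{-r/s}$. The coefficient of $t^{b+sk}Z^k\mu$ in
$\cL\Phi_0^{\bq}$ is therefore $\sum_r\binom{-r/s}{k}c_r$. Since $sm\ge1$, for $k<n$
we have
\[
b+2A+sk\le2sm(b+2A)<sl .
\]
So these sums vanish for $0\le k<n$. If $s=0$, the coefficient of $t^bZ^k\mu$ is
$\sum_rr^kc_r/k!$, and it also vanishes for $0\le k<n$. In both cases the Vandermonde
determinant shows that all $c_r$ are zero.
\end{proof}

Our first application shows that the possible growth rates have gaps. Put
$C=9(d+1)$.

\begin{lemma}\label{gap}
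If $\varepsilon\le1/(Cm)$, then the $F_{i,q}$ are $s$--bounded.
\end{lemma}

\begin{proof}
Let $g(k)$ be the least element of $\frac1m\Z_{\ge0}$ such that $a\ge-g(k)$ for all
terms $z^aX^{k'}$, $k'\le k$, of the $F_{i,q}$. By Lemma \ref{local}(2),
\begin{equation}\label{uniform}
f_{a,a'}\text{ has no terms of degree $\le k$ in $X_0$ if }a<-g(k).
\end{equation}
This holds for every $a'$ and in every degree in the other variables.

Take the coefficient of $t^{2N}$ in \eqref{recover} and separate the exponentials.
Each $F_{i,q}$ becomes a finite sum of coefficients $[t^{a'}X^\kappa]\Phi_0^{\bq}$
multiplied by polynomials in $y_0,z_0$. Here $X^\kappa$ is a monomial in the
coordinates of the cluster of $D_0$. Let $c_1$ bound all $a'$ and $|\kappa|$ in these
sums. Multiplication by $y_0$ or $z_0$ lowers neither the power of $z_0$ nor that of
$X_0$.

Suppose that $g(k)>g(k-1)$ for some large $k$. Then $z^{-g(k)}X^k$ appears in some
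$F_{i,q}$. Hence some $f_{a,a'}$ with $a\le-g(k)$ and $a'\le c_1$ has a nonzero
coefficient at $X_0^{k'}X^\kappa$, where $k'\le k$ and $|\kappa|\le c_1$. Apply
Lemma \ref{CH} with $K=2k$. Then $l\le8m\varepsilon k+O(1)$, so
$(d+1)l\le\frac89k+O(1)$. For large $k$ it follows that $dl\le k$, and that
$\cL f_{a,a'}$ has no terms of degree $\le k+c_1$, where
$\cL=\prod_{j\in J}p(\partial_0+\partial_j)$.

The polynomial $\cL$ is monic in $\partial_0$, and its total degree equals its degree
in $\partial_0$, which is at most $dl$. So $\partial_0^{k'}=S\cL+S'$, where
$\deg S\le k'$ and $S'$ has degree at most $k-1$ in $\partial_0$. At the origin,
$\partial^\kappa S\cL f_{a,a'}$ vanishes by the previous paragraph. Also
$\partial^\kappa S'f_{a,a'}$ vanishes there by \eqref{uniform}, because $a<-g(k-1)$.
So the coefficient of $X_0^{k'}X^\kappa$ is zero, a contradiction. Thus $g$ is
eventually constant.
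\end{proof}

\begin{coro}\label{rational}
Suppose that $w$ has type $(Q,s_1)$ with $|Q|\le d$. Then $w$ has type $(Q,s^*)$ for
a rational number $s^*\le s_1$ with denominator at most $C\,d!$.
\end{coro}

\begin{proof}
We may discard those $q$ for which all $F_{i,q}$ vanish. The series $F_iw$ involve
only integral powers of $z$. By uniqueness, the substitution
$z^{1/m}\mapsto\exp(2\pi\sqrt{-1}/m)z^{1/m}$ permutes $Q$ and the $F_{i,q}$. Its
$d!$--th power fixes them, so all their exponents lie in $\frac1{d!}\Z$.

Let $s^*\ge0$ be the infimum of the $s$ for which all $F_{i,q}$ are $s$--bounded.
Suppose that $s^*$ is irrational or has denominator $n'>C\,d!$. Then there is a
fraction $s=u/n\ge0$ with $0<s^*-s<1/(C\,d!\,n)$. In the first case take a continued
fraction convergent, and in the second solve $s^*-u/n=1/(nn')$. Lemma \ref{gap} with
$m=d!\,n$ then contradicts the definition of $s^*$. So $s^*$ has denominator at most
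$C\,d!$. Lemma \ref{gap} with $s=s^*$ shows that the infimum is attained.
\end{proof}

The second application makes the roots $-\partial_j$ act by scalars.

\begin{lemma}\label{step}
Let $H$ be saturated and let $0\ne w\in H$ have type $(Q,s)$. Then there are an
extension $\kk'$ of $\kk$ of finite transcendence degree, a saturated module $H'$ over
$\kk'$, and $0\ne w'\in H'$ with the following property. If $s>0$, then $w'$ has type
$(Q',s')$ with $s'<s$ and $|Q'|\le d$. If $s=0$, then all $F_iw'$ are elementary.
\end{lemma}

\begin{proof}
Use the setting above with $s_1=s$ and $\varepsilon=0$. By Lemma \ref{unit} we can
choose labels such that $D_0w\ne0$. Choose a nonzero component
$\exp(\bq')\sum_{a'}t^{a'}h_{a'}(X)$ of $D_0w$. Let $h=h_{a_0}\in H[[X]]$ be its lowest
nonzero coefficient. For $q\in Q$ put $J(q)=\{j\ge1:\bq'(z_j)=-q\}$. These are
disjoint subsets of $\{1,\dots,d\}$.

The modes of $U$ act coefficientwise on $H[[X]]$, and they commute with
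$R=\kk[\partial_1,\dots,\partial_d]$. The vectors $f$ such that $Y(b,\zeta)f$ is a
Laurent series for all $b\in U$ form a weak $U$--module $\widehat H$. We have
$h\in\widehat H$. Indeed, by Lemma \ref{local}(2) the powers of $\zeta$ in
$P\,Y(b,\zeta)D_0w$ are bounded below. The coefficient of $t^{a_0}$ in its
$\bq'$--component is a power of $\zeta$ times $Y(b,\zeta)h$.

Let $N\subset\widehat H$ be the set of $f$ such that, for some $c$ and all $i$,
\begin{equation}\label{star}
F_if=\sum_{q\in Q}\exp\bigl(q(y)-q(z)\bigr)\sum_{a\ge-c}z^a\phi_{q,a}(X_0),\qquad
\prod_{j\in J(q)}p_{a,c}(\partial_0+\partial_j)\,\phi_{q,a}=0 .
\end{equation}
Here $a\in\frac1m\Z$ and $\phi_{q,a}\in\widehat H[[X_0]]$. We put
$p_{a,c}(\xi)=\xi^{\lfloor2m(a+c)\rfloor+1}$ if $s>0$. If $s=0$, we put
$p_{a,c}(\xi)=\prod(\xi-r)$, the product over $r\in\frac1m\Z\cap[-c,a+c]$.

Series of the form \eqref{star} are stable under multiplication by $z^{\pm1}$ and
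$y^{\pm1}$, after enlarging $c$. For $s>0$, a factor $(z^sX_0)^k$ raises the required
exponent by $k$ and the permitted exponent by at least $k$. For $s=0$, a factor
$\exp(\pm X_0)$ shifts the roots by $\pm1$.

The coefficient of $t^{a_0}$ in the $\bq'$--component of $\Phi_0$ is
$(y_0z_0)^{2dL}F_{i_0}(y_0,z_0)h$. Lemma \ref{CH}, with $K$ arbitrarily large, shows
that it has the form \eqref{star}. Thus $h\in N$.

The space $N$ is $R$--stable. It is also a submodule. Indeed, Lemma \ref{local}(1)
for $F_i$ and $Y(b,\zeta)$ expresses $(yz)^LF_i\,b_nf$ through the $F_i\,b_{n'}f$ with
$n'>n$ and the $b_{n'}F_if$, with coefficients in $\kk[y,z]$. Descending induction on
$n$ gives $b_nf\in N$.

Some coefficient map $N\to H$ is nonzero, and $H$ is saturated. So $W$ occurs in $N$.
Lemma \ref{spec} gives a saturated module $H'$ over a field $\kk'$, on which
$\partial_j$ acts by a scalar $-\lambda_j$. Condition \eqref{star} passes to
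$R$--stable submodules by \eqref{subspace}, and clearly to quotients and extensions of
scalars. So it holds for any $0\ne w'\in H'$. It is now an ordinary differential
equation in $X_0$ with constant coefficients.

Suppose that $s>0$. Then $\phi_{q,a}$ is a sum of terms $\exp(\lambda_jX_0)X_0^k$ with
$j\in J(q)$ and $k<d\,(2m(a+c)+1)$. A series in the monomials $z^aX_0^k$ subject to
this inequality is $s'$--bounded for $s'=s-1/(2md)$. Moreover $X_0=y^{-s}-z^{-s}$. So
$w'$ has type $(Q',s')$ with $Q'=\{q+\lambda_jy^{-s}:q\in Q,\ j\in J(q)\}$.

Suppose that $s=0$. Then $z^a\phi_{q,a}$ is a sum of terms
$(y/z)^{\lambda_j}\log(y/z)^k\,y^rz^{a-r}$ with $k<d$, $r\ge-c$ and $a-r\ge-c$. So
$F_iw'$ is elementary.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{LT}.}
The module $W$ is saturated. By Lemma \ref{slope}, any $0\ne w\in W$ has type
$(\{0\},s)$ for some $s$. Apply Corollary \ref{rational} and Lemma \ref{step}
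alternately. The numbers $s^*\ge0$ decrease strictly and have denominators at most
$C\,d!$. So $s^*=0$ after finitely many steps, and one more application of
Lemma \ref{step} finishes the proof. \qed

\section{Main result}\label{sec:main}

\begin{thm}\label{main1}
Every irreducible weak $V^G$--module $W$ occurs in a twisted $V$--module over an
algebraically closed field of finite transcendence degree over $\C$.
\end{thm}

It remains to build a twisted module from the vector in Theorem \ref{LT}. We do so by
the familiar reconstruction of a module from its correlation functions. In the next
three lemmas, $H$ is a weak $U$--module over $\kk$, and $w\in H$ is a vector for which
all $F_iw$ are elementary.

\begin{defn}
A linear map $f:V\to H\{z\}$ is \emph{continuable} if there are even integers $L(u,v)$
and finite-dimensional subspaces $\cP_v\subset\cP$, with
$\cP_v\subset\kk[y^{\pm1}]$ for $v\in U$, such that the following holds. For all $n$
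and $u_1,\dots,u_n\in V$, the series
\[
\prod_{a<b}(x_a-x_b)^{L(u_a,u_b)}f\bigl(u_1(x_1)\cdots u_n(x_n)\bigr)
\]
is the expansion at $y_a=z+x_a$ of an element of
$H[[y_1,\dots,y_n]]\,(\cP_{u_1}\otimes\dots\otimes\cP_{u_n})$.
\end{defn}

This element is unique by Lemma \ref{unique}. Dividing it by the prefactor gives an
element $f\langle u_1(y_1)\cdots u_n(y_n)\rangle$ of
$H\{y_1,\dots,y_n\}[(y_a-y_b)^{-1}]$. By uniqueness these elements are multilinear and
symmetric. For the same reason they are \emph{compatible with operator products}:
expansion at $y_1=y_2+x$ replaces $u_1(y_1)u_2(y_2)$ by $(Y(u_1,x)u_2)(y_2)$.

\begin{lemma}\label{cont}
The map $\psi_w(v)=Y_H(\pi v,z)w$ is continuable.
\end{lemma}

\begin{proof}
Suppose first that $u_1,\dots,u_r\in E$ and $u_{r+1},\dots,u_n\in U$. Let $\Theta$ be
$\psi_w$ applied to the numerator of $u_1(x_1)\cdots u_n(x_n)$. It is a series on the
cluster $z,y_1,\dots,y_n$. By translation covariance, it is killed by $\partial_z$ at
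fixed $y_a$.

Form the product of Lemma \ref{local} for the following fields:
$F_{i_a}(y_a,z_a)$ for $a\le r$; $Y_H(u_a,y_a)$ for $a>r$; and the field of the
invariant part of $\vac\otimes u_1\otimes\dots\otimes u_r$ on a cluster
$z,t_1,\dots,t_r$. This product is a power series in the $t_a-z$ with coefficients in
$H\{y_1,\dots,y_n,z_1,\dots,z_r,z\}$. By Lemma \ref{local}(2), its dependence on $y_a$
is through a finite-dimensional space $\cP_{u_a}$ which depends only on $u_a$. Its
expansion is $\psi_w$ applied to the numerator of
\[
\prod_{a\le r}\Bigl(\sum_\beta e_\beta(y_a)\,v_{i_a}(e^*_\beta)(z_a)\,u_a(t_a)\Bigr)
\prod_{a>r}u_a(y_a),
\]
with positions measured from $z$.

Contracting each $z_a$ with $t_a$ turns this into $u_1(y_1)\cdots u_n(y_n)$, which does
not depend on the $t_a$. Clear denominators and compare coefficients of the $t_a-z$, as
in Lemma \ref{unit}. For some $N$, the series $\prod_a(y_a-z)^N\Theta$ is then a finite
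sum of Taylor coefficients of our product in the $z_a-z$ and $t_a-z$, multiplied by
polynomials in $y_a,z$. Applying $\partial_z^{nN}$ shows that $\Theta$ is the expansion
of an element of $H\{y_1,\dots,y_n,z\}$, with the same spaces $\cP_{u_a}$. By
Lemma \ref{unique} this element is killed by $\partial_z$, so it does not involve $z$.

By Lemma \ref{gen}, each $v\in V$ is a finite linear combination of coefficients of
numerators of products of vectors in $U\cup E$. Fix one such expression for each
$v\notin U\cup E$. The functions for arbitrary $u_1,\dots,u_n$ are obtained from those
above by dividing by the factors which join different groups of points, and taking
finitely many Taylor coefficients within each group. The resulting pole order at
$y_a=y_b$ depends only on $u_a$ and $u_b$. The space $\cP_{u_a}$ is spanned by finitely
many products of derivatives of elements of the previous spaces, and depends only on
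$u_a$.
\end{proof}

Let $f$ be continuable. Consider
\[
\prod_{a<b}(t_a-t_b)^{L(u_a,u_b)}\,f\langle v(z)\,u_1(t_1)\cdots u_r(t_r)\rangle,
\]
and expand each $(z-t_a)^{-1}$ in nonnegative powers of $t_a$. The coefficient of a
monomial in the $t_a$ is a linear map $V\to H\{z\}$ in the argument $v$. This map is
continuable, with the same $L$. Its functions are the corresponding coefficients for
$f\langle v'_1(y_1)\cdots v'_n(y_n)u_1(t_1)\cdots u_r(t_r)\rangle$. Each $\cP_{v'}$ only
has to be multiplied by finitely many negative powers of $y$, independently of $n$.
Dividing by the prefactor, we obtain an expression
$\langle u_1(t_1)\cdots u_r(t_r)\rangle f$ whose coefficients are continuable maps.

Let $M$ be the span of all the coefficients obtained in this way from $\psi_w$. Put
$Y(u,t)f=\langle u(t)\rangle f$.

\begin{lemma}\label{module}
$M$ is a $\cP$--module generated by $\psi_w$. The $U$--submodules generated by
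$\psi_w\in M$ and by $w\in H$ are isomorphic.
\end{lemma}

\begin{proof}
By construction, $Y(u_1,t_1)\cdots Y(u_r,t_r)f$ is the expansion of
$\langle u_1(t_1)\cdots u_r(t_r)\rangle f$ in the region $|t_1|>\dots>|t_r|$. So $M$ is
stable, and the brackets lie in $M\{t_1,\dots,t_r\}[(t_a-t_b)^{-1}]$. They are symmetric
and compatible with operator products, because the functions $f\langle\cdots\rangle$ are.
This gives Definition \ref{def:tw}(2). Condition (1) follows from the choice of $\cP_b$
for $b\in U$.

Let $b\in U$, and let $w'\in H$ satisfy $\psi_{w'}\in M$. Since $\pi$ is $U$--linear,
$\psi_{w'}\langle v(z)b(t)\rangle$ expands to $Y_H(\pi v,z)Y_H(b,t)w'$. Hence
$b_n\psi_{w'}=\psi_{b_nw'}$. Finally $\psi_{w'}(\vac)=w'$, so $w'\mapsto\psi_{w'}$ is
injective.
\end{proof}

Choose a $\Gamma$--stable subspace $\cP'\subset\cP$, spanned by finitely many monomials,
which contains the spaces $\cP_{e_\beta}$ of $\psi_w$. Then
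$Y(e,y)M\subset M((y))\cP'$ for $e\in E$.

\begin{lemma}\label{galois}
There are a finitely generated commutative algebra $R$ of endomorphisms of $M$ and
elements $c_\gamma\in\End(E)\otimes R$, depending linearly on $\gamma|_{\cP'}$, such
that for all $\gamma\in\Gamma$
\begin{equation}\label{cgamma}
\gamma\,Y(e,y)=Y(c_\gamma e,y)\quad(e\in E),\qquad
c_\gamma^{\otimes n}\text{ fixes }(E^{\otimes n})^G\text{ pointwise}\quad(n\ge1).
\end{equation}
\end{lemma}

\begin{proof}
We compute inside the brackets $\langle\cdots\rangle f$, with arbitrary further
insertions. Write ${}^\gamma u(t)$ for the insertion $u(t)$ followed by the action of
$\gamma$ in the variable $t$. If a group of insertions forms a $G$--invariant tensor,
then applying $\gamma$ to all of them has no effect. Indeed, expanding the group at one
point is injective, commutes with $\gamma$, and produces insertions from $U$, which
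$\gamma$ fixes. In particular,
\[
\sum_\beta e_\beta(y)\,v_i(e^*_\beta)(z)\,{}^\gamma e(t)
=\sum_\beta{}^\gamma e_\beta(y)\,{}^\gamma v_i(e^*_\beta)(z)\,{}^\gamma e(t).
\]
Put $c_\gamma(\alpha,e;t)=\sum_i\Res_{z=t}(z-t)^{n_i}v_i(\alpha)(z)\,{}^\gamma e(t)$.
Contracting $z$ with $t$ gives
\begin{equation}\label{frame}
\sum_\beta e_\beta(y)\,c_\gamma(e^*_\beta,e;t)={}^\gamma e(y).
\end{equation}
Insert $v_i(\alpha)(z)$ in \eqref{frame} and contract $z$ with $y$. We get
$c_\gamma(\alpha,e;t)=c_\gamma(\alpha,e;y)$. So this insertion is independent of $t$,
and it defines an operator $c_\gamma(\alpha,e)$ on $M$.

By symmetry of the brackets, $(t-y)^N[c_\gamma(\alpha,e),Y(v,y)]=0$ for large $N$. The
coefficient of $t^N$ shows that the commutator is zero. Thus these operators are
endomorphisms of $M$. They commute with each other, since each is constructed from the
fields. They depend linearly on $\gamma|_{\cP'}$, so they span a finite-dimensional
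space. Let $R$ be the algebra they generate, and put
$c_\gamma e=\sum_\beta e_\beta\otimes c_\gamma(e^*_\beta,e)$. Then \eqref{frame} is the
first identity in \eqref{cgamma}.

Let $\xi\in(E^{\otimes n})^G$. Its insertion at $y_1,\dots,y_n$ is unchanged by
$\gamma$. By \eqref{frame}, the insertion of $c_\gamma^{\otimes n}\xi-\xi$ is zero.
Applying \eqref{contract} at each $y_a$ gives $c_\gamma^{\otimes n}\xi=\xi$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{main1}.}
Take $H$ and $w$ from Theorem \ref{LT}. Since $H$ is saturated, Lemma \ref{module} shows
that $W$ occurs in $M$. Lemma \ref{spec} gives a $\cP$--module $M'$ over a field $\kk'$,
in which $W$ occurs and on which $R$ acts by scalars. Let $\Gamma'$ be the group
\eqref{gamma} for $\kk'$.

We claim that \eqref{cgamma} holds on $M'$ for all $\gamma\in\Gamma'$, with
$c_\gamma\in\End(E\otimes\kk')$. The action of $\gamma$ on $\cP'$ depends only on $c$ and
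on the restrictions of $\omega$ and $\chi$ to certain finitely generated subgroups. These
data are the points of a $\kk$--variety $\Omega$, the product of an affine line and two
diagonalizable groups. Since $\kk^\times$ is divisible, every point of $\Omega(\kk)$
comes from $\Gamma$. Both $\gamma|_{\cP'}$ and $c_\gamma$ are regular functions on
$\Omega$. So the identities \eqref{cgamma} extend from $\Omega(\kk)$ to $\Omega(\kk')$,
which proves the claim.

A reductive subgroup of $GL(E)$ is the stabilizer of its invariants in the spaces
$E^{\otimes a}\otimes E^{*\otimes b}$ \cite[Proposition 3.1]{De}. Since $E$ is self-dual,
$c_\gamma$ fixes a nondegenerate invariant tensor in $E\otimes E$. So it is invertible
and fixes all these invariants. Hence $c_\gamma\in G(\kk')$.

The identity $\gamma Y(v,y)=Y(c_\gamma v,y)$ holds for $v\in U\cup E$. By
Definition \ref{def:tw}(2), the vectors $v$ satisfying it form a subalgebra. By
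Lemma \ref{gen} it holds on all of $V$. Finally, $Y$ is injective on $E\otimes\kk'$ by
Lemma \ref{dual}, so $\sigma(\gamma)=c_\gamma$ is a homomorphism. Thus $M'$ is a twisted
module. \qed

\begin{thm}\label{main2}
For an irreducible weak $V^G$--module $W$ the following are equivalent.
\begin{itemize}
\item[(1)] $W$ occurs in a twisted $V$--module over $\C$.
\item[(2)] $W$ is a submodule of an irreducible twisted $V$--module over $\C$.
\item[(3)] For some $0\ne w\in W$ and some sufficiently large $L$, all $F_i(y,z)w$ are
elementary.
\end{itemize}
\end{thm}

\begin{proof}
Clearly (2) implies (1). In a twisted module, all $F_if$ are elementary for large $L$, by
Definition \ref{def:tw}(2). This property passes to $U$--submodules by \eqref{subspace},
and to quotients. So (1) implies (3).

Assume (3), and construct $M$ with $\kk=\C$ and $H=W$. It is generated by $\psi_w$, so it
has an irreducible quotient $M'$ in which $\psi_w$ is nonzero. By Lemma \ref{module}, $W$
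embeds in $M'$. The operators in $R$ are constructed from the fields, so they preserve
every submodule and act on $M'$. Since $M'$ has countable dimension, they act by scalars.
The last two paragraphs of the previous proof show that $M'$ is twisted.
\end{proof}

\section{Applications to finite, lattice and Heisenberg orbifolds}\label{sec:app}

\begin{coro}\label{finite}
If $G$ is finite, every irreducible weak $V^G$--module is a submodule of an irreducible
weak $g$--twisted $V$--module for some $g\in G$.
\end{coro}

\begin{proof}
Let $n=|G|$. The fields of a twisted module $M$ are fixed by all $n$--th powers in
$\Gamma$, so they take values in $M((y^{1/n}))$. On this space $\Gamma$ acts through a
cyclic group. Definition \ref{def:tw} then becomes the description of weak $g$--twisted
modules by locality and associativity \cite{Li,Ba}. In particular, a twisted module over
$\kk$ is also a twisted module over $\C$. Now apply Theorems \ref{main1} and \ref{main2}.
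\end{proof}

For infinite groups this stronger conclusion fails. Let $V=V_{\Z\alpha}$ be the lattice
vertex algebra with $(\alpha,\alpha)=2$, and let $G=\C^\times$ act through the lattice
grading. Then $V^G=M(1)$. Let $W_\lambda$ be the irreducible Whittaker module generated by
a vector $w$ with $\alpha(1)w=\lambda w$ and $\alpha(n)w=0$ for $n=0$ and $n\ge2$. Let
\[
W'=\C[\xi]\otimes\C[\alpha(-2),\alpha(-3),\dots],\qquad
\alpha(1)=\xi,\quad\alpha(-1)=-2\partial_\xi,\quad\alpha(0)=0,
\]
with the Fock action of the other modes. This is also an irreducible weak $M(1)$--module.

\begin{prop}\label{sharp}
\emph{(1)} For $\lambda\ne0$, the module $W_\lambda$ occurs in no twisted module whose
fields are free of exponentials.

\emph{(2)} The module $W'$ is a submodule of no twisted module over any field $\kk$. It
occurs in no twisted module over $\C$.
\end{prop}

\begin{proof}
(1) If the fields have no exponentials, then $x^LY(Y(e^\alpha,x)e^{-\alpha},z)f$ is
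$0$--bounded for every $f$, and this passes to subquotients. For $w\in W_\lambda$ and
$y=z+x$, this series is $\exp(\lambda/z-\lambda/y)$ times a nonzero element of
$W_\lambda[[y,z]]$. By Lemma \ref{unique} it is not $0$--bounded.

(2) The vector $1\in W'$ is killed by $\alpha(-1)$. Let $f$ be a vector with this property
in a twisted module. The commutator formula gives
$\alpha(-1)Y(e^\alpha,y)f=2y^{-1}Y(e^\alpha,y)f$. Comparing lowest powers of $y$, we get
$Y(e^\alpha,y)f=0$. By Definition \ref{def:tw}(2), $Y(Y(e^{-\alpha},x)e^\alpha,y)f=0$, and
the coefficient of $x^{-2}$ gives $f=0$. The last assertion follows from
Theorem \ref{main2}.
\end{proof}

\begin{rem}
Twisted modules of free field algebras are modules for explicit Lie algebras. Let $V=M(1)$
be the Heisenberg vertex algebra of a quadratic space $\h$, and let $G\subset O(\h)$ be
reductive. Given a twisted module, put $\h_\sigma=(\h\otimes\kk\{y\})^\Gamma$, where
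$\gamma$ acts by $\sigma(\gamma)\otimes\gamma$. For $f=\sum h_a\otimes f_a\in\h_\sigma$, the
field $\sum f_a(y)Y(h_a,y)$ is $\Gamma$--invariant, so it has a residue $h[f]$.
Definition \ref{def:tw}(2) gives
\[
\bigl[h[f],h[f']\bigr]=\Res_y\,(\partial_yf,f').
\]
This is the bosonic form of the algebra studied in \cite{FL}. By Theorem \ref{main1}, every
irreducible weak $M(1)^G$--module occurs in a restricted module for one of these Heisenberg
Lie algebras. The theorem applies in the same way to the Weyl vertex algebra of rank $n$ with
$G=GL_n$, whose orbifold is $\mathcal W_{1+\infty,-n}$ \cite{KR}. The case $n=1$ is the
infinite orbifold considered in \cite{AP,ALPY2}.
\end{rem}

\end{document}
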